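\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathbb K}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\title[Uniformization by unnested radicals]{Uniformization by unnested radicals and periods of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zariski asked in 1926 whether a general curve of large genus can be dominated by a solvable cover of the projective line. We answer this question for abelian covers, that is, for radicals which are not nested: in every characteristic, the generic curve of genus $g$ is dominated by an abelian cover of $\PP^1$ if and only if $g\le 2$. More strongly, for $g\ge3$ every morphism from such a cover to the generic Jacobian, or to the generic principally polarized abelian variety, of dimension $g$ is constant. The degree and the ramification of the cover are unrestricted, so this extends Pirola's theorem on hyperelliptic curves to all superelliptic and Artin--Schreier curves. The proof rests on an inequality for the periods of a quotient of the Jacobian of an abelian cover over a non-Archimedean field, which we establish on the skeleton of the cover. We also show that complex abelian varieties of dimension $g$ which are quotients of Jacobians of abelian covers of $\PP^1$ depend on at most $2g-1$ moduli. This bound is sharp.
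\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Having proved that a general complex curve of genus at least seven has no map to $\PP^1$ with solvable monodromy, Zariski \cite{Zar} added the following remark, given here in the translation of \cite{PS}:

\begin{quote}
``One may therefore think that for \emph{every} equation $f=0$ one can find a \emph{multiple} solution by radicals $x=x(t)$, $y=y(t)$, in which several values of $t$ correspond to every given point $(x,y)$ of the curve $f=0$. \dots\ It is unlikely that this could really happen, but in any case we have here a new problem \dots''
\end{quote}

In geometric terms, the problem is to decide whether a general curve $X$ is dominated by a solvable Galois cover $Y$ of $\PP^1$. The derived length of the Galois group is the depth to which the radicals are nested. In particular, by Kummer theory, $X$ is dominated by an \emph{abelian} cover exactly when it can be parametrized by rational functions of $t$ and of finitely many radicals $\sqrt[n_i]{f_i(t)}$ with $f_i\in\CC(t)$. Zariski's theorem is proved by counting branch points. This count says nothing about the new problem, since the genus of $Y$ and the number of its branch points are unbounded. Pirola and Schlesinger \cite{PS} showed that the two problems really differ, by finding a curve of genus seven which is dominated by a solvable cover of $\PP^1$ without being one.

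\medskip

The case of a single square root is well understood, even for abelian varieties. Pirola \cite{Pir} proved that a very general complex abelian variety of dimension at least three contains no hyperelliptic curve, and Oort and de Jong \cite{OdJ} took up the subject in arbitrary characteristic. The closest predecessor of our work is the theorem of Naranjo and Pirola \cite[Theorem 1.4]{NP} that complex abelian varieties of dimension $g$ which are quotients of hyperelliptic Jacobians depend on at most $2g-1$ moduli. They observe that a family with $2g$ moduli has a tangent vector killing two general holomorphic forms. They then use the fact that the hyperelliptic involution acts by $-1$ to show that the adjoint form of Collino and Pirola \cite{CP} vanishes.

\medskip

In this paper we settle Zariski's problem for any number of unnested radicals of any orders, in all genera and all characteristics, together with its analogue for abelian varieties. The problem for arbitrarily nested radicals remains open.

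We keep from \cite{NP} the idea of killing two general forms, and the count of $2g-1$ conditions. Two new difficulties appear. The forms coming from the abelian variety are spread over many eigenspaces of the Galois group, and the adjoint of two eigenforms is in general not invariant. Moreover, in characteristic $p$ the cover may be wildly ramified and the map to the abelian variety may be inseparable, so that differential forms need not see the geometry at all. We deal with both difficulties by degenerating the abelian variety and replacing forms by flows on the skeleton of $Y$. Flows can be given complex coefficients whatever the ground field is, and this allows us to replace the adjoint form by a \emph{Hermitian} Wronskian, which is invariant for every character.

\subsection{Notation}

Curves are smooth, projective and connected, and ground fields are algebraically closed. An \emph{abelian cover} is a finite separable Galois morphism of curves with abelian Galois group. The following symbols keep their meaning throughout.

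\begin{list}{}{\setlength{\labelwidth}{4em}\setlength{\labelsep}{1em}\setlength{\leftmargin}{6em}}
\item[$G$] a finite abelian group
\item[$\widehat G$] the group of characters $G\to\CC^\times$
\item[$Y\to B$] an abelian cover with group $G$
\item[$\K$] an algebraically closed field, complete for a nontrivial valuation $\val:\K^\times\to\RR$
\item[$\Gamma$] a finite connected graph with edge lengths $\ell(e)>0$
\item[$t(A)$] the toric rank of an abelian variety $A$ over $\K$
\item[$\rho(A)$] the period rank of $A$
\end{list}

\subsection{Overview}

Let $k_0\subset k$ be algebraically closed fields of any characteristic. A curve, or a principally polarized abelian variety, over $k$ is \emph{generic over $k_0$} if its moduli point lies above the generic point of $\mathcal M_g\otimes k_0$, respectively $\mathcal A_g\otimes k_0$. A very general complex curve or principally polarized abelian variety is generic over $\overline\QQ$.

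\begin{thm}\label{thm:generic}
Let $g\ge3$. Let $A/k$ be a principally polarized abelian variety of dimension $g$ which is generic over $k_0$, or the Jacobian of a curve of genus $g$ which is generic over $k_0$. Put $m=g(g+1)/2$ in the first case and $m=3g-3$ in the second. Suppose that $Y\to B$ is an abelian cover over $k$ and that there is a nonconstant morphism $Y\to A$. Then:
\begin{enumerate}
\item $B$ cannot be defined over $k_0$. In particular, $B\not\cong\PP^1$.
\item The genus of $B$ is at least $(m-2g+1)/4$.
\end{enumerate}
\end{thm}

Every curve of genus at most two is a separable double cover of $\PP^1$, and a curve of positive genus embeds in its Jacobian. We therefore obtain:

\begin{cor}[Zariski's problem for unnested radicals]\label{cor:zariski}
In any characteristic, the generic curve of genus $g$ is dominated by an abelian cover of $\PP^1$ if and only if $g\le2$.
\end{cor}

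Theorem~\ref{thm:generic} comes from an obstruction which can be tested on an individual abelian variety $A$ over $\K$. Uniformization attaches to $A$ a real square matrix of size $t(A)$. When $A^{\rm an}$ is the quotient of a torus by a lattice, its entries are the valuations of the multiplicative periods. The \emph{period rank} $\rho(A)$ is the dimension of the $\QQ$-vector space spanned by these entries.

\begin{thm}[Period inequality]\label{thm:introperiod}
Let $Y\to B$ be an abelian cover over $\K$ such that $\Jac(B)$ has good reduction. Then every quotient $A$ of $\Jac(Y)$ with $t(A)\ge1$ satisfies
\[
\rho(A)\le 2\,t(A)-1 .
\]
\end{thm}

A version for arbitrary $B$ is given in Theorem~\ref{thm:period}. Over the complex numbers, a separate argument gives the corresponding bound for all families, whether or not they degenerate.

\begin{thm}\label{thm:moduli}
Let $Z$ be an irreducible subvariety of a moduli space of polarized complex abelian varieties of dimension $g\ge1$. If a very general member of $Z$ is a quotient of the Jacobian of an abelian cover of $\PP^1$, then $\dim Z\le 2g-1$.
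\end{thm}

Hyperelliptic Jacobians attain this bound. One consequence is that the nesting in Cardano's formula cannot be removed by any change of parameter: a very general trigonal curve of genus at least three needs radicals of depth exactly two (Corollary~\ref{cor:cardano}).

Section~\ref{sec:graphs} proves an inequality for metric graphs, and Section~\ref{sec:periods} transfers it to abelian varieties over $\K$. Theorem~\ref{thm:generic} is proved in Section~\ref{sec:generic} and Theorem~\ref{thm:moduli} in Section~\ref{sec:complex}.

\section{Flows on metric graphs with abelian symmetry}\label{sec:graphs}

\subsection{Flows and the length pairing}

The graph $\Gamma$ may have loops and multiple edges. Let $V$ be its set of vertices and $E$ its set of oriented edges. An edge $e\in E$ goes from $e^-$ to $e^+$, and its reverse is written $-e$. A \emph{cochain} with values in a vector space is a function $x$ on $E$ with $x(-e)=-x(e)$. It is a \emph{flow} if $\sum_{e^-=v}x(e)=0$ for every $v\in V$. It is \emph{exact} if it has the form $dh(e)=h(e^+)-h(e^-)$ for a function $h$ on $V$.

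The rational flows form the space $H=H_1(\Gamma,\QQ)$, and the flows with values in a $\QQ$-vector space $U$ form $H\otimes U$. A complex cochain $x$ is exact if and only if $\sum_e x(e)z(e)=0$ for all $z\in H$. The \emph{length pairing}
\[
[x,y]=\frac12\sum_{e\in E}\ell(e)\,x(e)\,y(e)
\]
is a positive definite symmetric pairing $H\times H\to\RR$. For subsets $S,S'$ of $H$, we write $[S,S']\subset\RR$ for the $\QQ$-span of the numbers $[x,y]$ with $x\in S$ and $y\in S'$.

A pairing $\langle\ ,\ \rangle:U\times U'\to\RR$ of $\QQ$-vector spaces will be called \emph{rigid} if any two $\QQ$-linear endomorphisms $T$ of $U$ and $T'$ of $U'$ which satisfy $\langle Tx,y\rangle=\langle x,T'y\rangle$ for all $x,y$ are scalars.

\begin{thm}\label{thm:graph}
Let $G$ act on $\Gamma$ preserving lengths, and put $b=\dim H^G$. Let $H=W\oplus N$ with $[W,N]=0$ and $t=\dim W\ge2$.
\begin{enumerate}
\item If $b=0$, then $\dim_\QQ[W,W]\le 2t-1$.
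\item If the length pairing on $W$ is rigid, then $\dim_\QQ[W,W]\le 2t-1+4b$.
\end{enumerate}
\end{thm}

The action need not be faithful, and $W$ need not be stable under $G$. The proof occupies the remainder of this section.

\subsection{Separating pairs and their Wronskians}

The group $G$ acts on functions on $V$ and on $E$ by $\sigma f=f\circ\sigma^{-1}$. For $\chi\in\widehat G$, put
\[
f^\chi=\frac1{|G|}\sum_{\sigma\in G}\overline{\chi(\sigma)}\,\sigma f .
\]
Then $f=\sum_\chi f^\chi$ and $\sigma f^\chi=\chi(\sigma)f^\chi$. This operation preserves flows and exact cochains. Define $\alpha^\chi(e)\in\Hom_\QQ(W,\CC)$ by $\alpha^\chi(e)(w)=w^\chi(e)$.

Two linearly independent elements $w_1,w_2\in W$ form a \emph{separating pair} if the map
\[
p:\Hom_\QQ(W,\CC)\to\CC^2,\qquad p(f)=(f(w_1),f(w_2)),
\]
is injective on $\CC\alpha^\chi(e)+\CC\alpha^\chi(e')$ for all $\chi\in\widehat G$ and all $e,e'\in E$.

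\begin{lemma}\label{lem:pair}
Separating pairs exist. For any such pair, the space $R=[w_1,H]+[w_2,H]$ has dimension at most $2t-1$ over $\QQ$.
\end{lemma}

\begin{proof}
The injectivity of $p$ on a given subspace of dimension at most two is a nonempty Zariski open condition on $(w_1,w_2)\in(W\otimes\CC)^2$, and so is linear independence. There are finitely many conditions, and $W^2$ is Zariski dense in $(W\otimes\CC)^2$. This proves existence.

Extend the pair to a basis $w_1,\dots,w_t$ of $W$. Since $[W,N]=0$ and the pairing is symmetric, $R$ is spanned by the numbers $[w_1,w_j]$ with $j\ge1$ and $[w_2,w_j]$ with $j\ge2$.
\end{proof}

Fix a separating pair. Let $\Lambda\subset\RR$ be the $\QQ$-span of the edge lengths, and let $\Xi_0$ be the annihilator of $R$ in the finite-dimensional real vector space $\Xi=\Hom_\QQ(\Lambda,\RR)$. By Lemma~\ref{lem:pair}, $\Xi_0$ has codimension at most $2t-1$.

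Let $\xi\in\Xi_0$ and $\chi\in\widehat G$. The function $c(e)=\xi(\ell(e))$ is real and $G$-invariant. One can think of it as a new system of edge lengths, which are allowed to be zero or negative. For $z\in H$ and $i=1,2$ we have
\[
\sum_e c(e)w_i(e)z(e)=2\,\xi([w_i,z])=0 .
\]
Hence $cw_i$ is exact, and so is $cw_i^\chi=(cw_i)^\chi$. Consider the $\CC^2$-valued flow
\[
a(e)=p(\alpha^\chi(e))=(w_1^\chi(e),w_2^\chi(e)).
\]
Since $\Gamma$ is connected, there is a unique function $h:V\to\CC^2$ such that
\begin{equation}\label{eq:potential}
dh=c\,a\qquad\text{and}\qquad\sum_{v\in V}h(v)=0 .
\end{equation}
By uniqueness, $h$ depends $\RR$-linearly on $\xi$ and satisfies $\sigma h=\chi(\sigma)h$. We view elements of $\CC^2$ as columns, write $*$ for the conjugate transpose, and define the \emph{Wronskian}
\[
J^\chi_\xi(e)=h(e^-)\,a(e)^*-a(e)\,h(e^-)^* .
\]

\begin{lemma}\label{lem:wronskian}
The Wronskian $J=J^\chi_\xi$ is a $G$-invariant flow with values in the skew-Hermitian $2\times2$ matrices. Consequently $\xi\mapsto J^\chi_\xi$ is a linear map from $\Xi_0$ to a real vector space of dimension $4b$.
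\end{lemma}

\begin{proof}
The matrix $J(e)$ is visibly skew-Hermitian. We have $h(e^+)=h(e^-)+c(e)a(e)$ with $c(e)$ real, so
\begin{align*}
J(-e)&=-h(e^+)a(e)^*+a(e)h(e^+)^*\\
&=-J(e)-c(e)a(e)a(e)^*+c(e)a(e)a(e)^*=-J(e).
\end{align*}
The sum of $J(e)$ over the edges leaving a vertex vanishes because $a$ is a flow. An element $\sigma\in G$ multiplies both $h$ and $a$ by $\chi(\sigma)$, so it multiplies $J$ by $|\chi(\sigma)|^2=1$. The last assertion holds because the skew-Hermitian $2\times2$ matrices form a real vector space of dimension four.
\end{proof}

The next proposition is the main step. When the Wronskian vanishes, exactness spreads from the separating pair to all of $W$.

\begin{prop}\label{prop:spread}
Let $\xi\in\Xi_0$ and $\chi\in\widehat G$. If $J^\chi_\xi=0$, then $cw^\chi$ is exact for every $w\in W$.
\end{prop}

\begin{proof}
Write $\alpha=\alpha^\chi$. We may assume that $\alpha$ is not identically zero. Let $\Sigma=\bigcup_{e\in E}\CC\alpha(e)$. Any two elements of $\Sigma$ lie in one of the spaces $\CC\alpha(e)+\CC\alpha(e')$, so $p$ is injective on $\Sigma$.

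Suppose that $\alpha(e)\ne0$, so that $a(e)\neq0$. Multiplying the equation $J^\chi_\xi(e)=0$ on the right by $a(e)$ gives
\[
\|a(e)\|^2\,h(e^-)=\bigl(h(e^-)^*a(e)\bigr)\,a(e).
\]
The same applies to $-e$. We conclude that
\begin{equation}\label{eq:parallel}
h(e^-),\ h(e^+)\in p\bigl(\CC\alpha(e)\bigr)\qquad\text{whenever }\alpha(e)\ne0 .
\end{equation}
If instead $\alpha(e)=0$, then $h(e^-)=h(e^+)$ by \eqref{eq:potential}. Thus the set of vertices $v$ with $h(v)\in p(\Sigma)$ is nonempty and contains all neighbors of each of its elements. As $\Gamma$ is connected, it is all of $V$. Let $\widetilde h(v)$ be the unique element of $\Sigma$ with $p(\widetilde h(v))=h(v)$.

\medskip
\noindent\textbf{Claim:} $d\widetilde h=c\,\alpha$.
\medskip

If $\alpha(e)=0$, then $h(e^-)=h(e^+)$, so both sides vanish at $e$. If $\alpha(e)\neq0$, then $\widetilde h(e^-)$ and $\widetilde h(e^+)$ lie in $\CC\alpha(e)$, by \eqref{eq:parallel} and the uniqueness of the lift. Hence $d\widetilde h(e)-c(e)\alpha(e)$ lies in $\CC\alpha(e)$. Its image under $p$ is $dh(e)-c(e)a(e)=0$, so it is zero. This proves the claim.

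Evaluating at $w\in W$, we find that $cw^\chi$ is the differential of the function $v\mapsto\widetilde h(v)(w)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:graph}}

The annihilator of $[W,W]$ in $\Xi$ has codimension $\dim_\QQ[W,W]$. It therefore suffices to show that this annihilator contains a subspace of codimension at most $2t-1$ in case (1), and at most $2t-1+4b$ in case (2).

Suppose that $b=0$, and let $\xi\in\Xi_0$. By Lemma~\ref{lem:wronskian}, $J^\chi_\xi=0$ for every $\chi$. By Proposition~\ref{prop:spread}, $cw=\sum_\chi cw^\chi$ is exact for all $w\in W$. Hence
\[
\xi([w,w'])=\frac12\sum_e c(e)w(e)w'(e)=0\qquad(w,w'\in W).
\]
Thus $\Xi_0$ annihilates $[W,W]$, which proves (1).

Now suppose that the pairing on $W$ is rigid. For $\sigma\in G$, let $T_\sigma:W\to W$ be $\sigma$ followed by the projection along $N$. Then
\[
[T_\sigma w,w']=[\sigma w,w']=[w,\sigma^{-1}w']=[w,T_{\sigma^{-1}}w'],
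\]
so $T_\sigma$ is a scalar $r_\sigma\in\QQ$. The numbers $r^\chi=|G|^{-1}\sum_\sigma\overline{\chi(\sigma)}r_\sigma$ add up to $r_1=1$. Fix $\chi$ with $r^\chi\ne0$, and let $\Xi_1\subset\Xi_0$ be the kernel of $\xi\mapsto J^\chi_\xi$. By Lemma~\ref{lem:wronskian}, its codimension in $\Xi$ is at most $2t-1+4b$. For $\xi\in\Xi_1$ and $w,w'\in W$, Proposition~\ref{prop:spread} gives
\[
0=\frac12\sum_e c(e)w^\chi(e)w'(e)
=\frac1{|G|}\sum_\sigma\overline{\chi(\sigma)}\,\xi([\sigma w,w'])
=r^\chi\,\xi([w,w']).
\]
Thus $\Xi_1$ annihilates $[W,W]$, which proves (2). \qed

\begin{example}[A graph attaining the bound]
Take a trivalent tree with $t+1$ leaves, and give its $2t-1$ edges $\QQ$-linearly independent lengths. Glue two copies along their leaves, and let $G=\ZZ/2\ZZ$ exchange the copies. Then $\dim H=t$ and $b=0$. For each edge $e$ of the tree there are two paths between leaves whose only common edge is $e$, and their doubles pair to $\pm2\ell(e)$. Hence $\dim_\QQ[H,H]=2t-1$.
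\end{example}

\section{The period pairing and the period inequality}\label{sec:periods}

\subsection{The period pairing of an abelian variety}

We recall the facts about non-Archimedean uniformization that we need; see \cite{BL} and \cite[\S4]{BR}. They hold with no restriction on the characteristic of $\K$ or of its residue field.

Let $A$ be an abelian variety over $\K$. The universal cover of $A^{\rm an}$ is an extension of an abelian variety with good reduction by a torus, whose dimension is the \emph{toric rank} $t(A)$. Thus $t(A)\le\dim A$, and $t(A)=0$ exactly when $A$ has good reduction. Let $M_A$ be the character group of the torus tensored with $\QQ$, and let $L_A=H_1(A^{\rm an},\QQ)$. Both spaces have dimension $t(A)$. Tropicalization defines the nondegenerate \emph{period pairing}
\[
\langle\ ,\ \rangle_A:L_A\times M_A\to\val(\K^\times)\subset\RR ,
\]
and $\rho(A)$ is the dimension of the $\QQ$-span of its values. This construction has the following properties.

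\begin{itemize}
\item[(U1)] It is compatible with extension of the complete valued field $\K$.
\item[(U2)] A homomorphism $\varphi:A\to A'$ induces maps $\varphi_*:L_A\to L_{A'}$ and $\varphi^*:M_{A'}\to M_A$, additively and functorially in $\varphi$, and $\langle\varphi_*x,y\rangle_{A'}=\langle x,\varphi^*y\rangle_A$.
\item[(U3)] If $Y$ is a curve with skeleton $\Gamma$, then $L_{\Jac(Y)}$ and $M_{\Jac(Y)}$ are canonically identified with $H_1(\Gamma,\QQ)=H_1(Y^{\rm an},\QQ)$, and the period pairing becomes the length pairing \cite[\S2]{BR}.
\end{itemize}

\subsection{The period inequality}

The first part of the following result is Theorem~\ref{thm:introperiod}.

\begin{thm}\label{thm:period}
Let $\pi:Y\to B$ be an abelian cover over $\K$, and let $\varphi:\Jac(Y)\to A$ be a surjective homomorphism with $t=t(A)\ge1$.
\begin{enumerate}
\item If $\Jac(B)$ has good reduction, then $\rho(A)\le2t-1$.
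\item If the period pairing of $A$ is rigid, then $\rho(A)\le2t-1+4\,t(\Jac(B))$.
\end{enumerate}
\end{thm}

\begin{proof}
If $t=1$, then $\rho(A)=1$. We may therefore assume that $t\ge2$, so that $Y$ has genus at least two. Let $\Gamma$ be the skeleton of the stable model of $Y$. By uniqueness of the stable model, $G$ acts on $\Gamma$ preserving lengths. Under (U3), the resulting action on $H=H_1(\Gamma,\QQ)$ is the natural action on $L_{\Jac(Y)}$.

The endomorphism $\sum_{\sigma\in G}\sigma$ of $\Jac(Y)$ equals $\pi^*\pi_*$, and so it factors through $\Jac(B)$. The image of the induced endomorphism of $H$ is $H^G$. Therefore
\[
b=\dim H^G\le t(\Jac(B)).
\]

By Poincar\'e reducibility, there is $\psi:A\to\Jac(Y)$ such that $\varphi\psi$ is multiplication by a positive integer. Hence $\varphi_*:H\to L_A$ is surjective and $\varphi^*:M_A\to H$ is injective. Put $W=\varphi^*M_A$ and $N=\ker\varphi_*$. By (U2) and (U3),
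\begin{equation}\label{eq:adjoint}
[x,\varphi^*y]=\langle\varphi_*x,y\rangle_A\qquad(x\in H,\ y\in M_A).
\end{equation}
Thus $[W,N]=0$. Since the length pairing is positive definite, $W\cap N=0$. As $W$ has dimension $t$ and $N$ has codimension $t$, we get $H=W\oplus N$.

It follows that $\varphi_*:W\to L_A$ and $\varphi^*:M_A\to W$ are isomorphisms. By \eqref{eq:adjoint}, they identify the length pairing on $W$ with the period pairing of $A$. In particular $\rho(A)=\dim_\QQ[W,W]$, and one pairing is rigid if and only if the other is. Both assertions now follow from Theorem~\ref{thm:graph}.
\end{proof}

\section{Generic curves and generic abelian varieties}\label{sec:generic}

In this section $\K=k_0((s^{\RR}))$ is the field of Hahn series over $k_0$. It is complete and algebraically closed, its value group is $\RR$, and its valuation is trivial on $k_0$.

\subsection{Degenerations with independent periods}

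\begin{lemma}\label{lem:trdeg}
Let $A$ be an abelian variety over $\K$.
\begin{enumerate}
\item If $A$ is defined over an algebraically closed field $F$ with $k_0\subset F\subset\K$, then $\rho(A)\le\trdeg(F/k_0)$.
\item If $t(A)=\dim A>0$ and the period pairing is rigid, then $A$ is simple.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If the valuation is trivial on $F$, then $A$ has good reduction and $\rho(A)=0$. Otherwise, apply (U1) to the completion of $F$. It shows that the period pairing takes its values in $\val(F^\times)$. Elements of $F^\times$ with $\QQ$-linearly independent valuations are algebraically independent over $k_0$, because distinct monomials in them have distinct valuations. The inequality follows.

(2) Suppose that $A$ is isogenous to $A_1\times A_2$ with both factors nonzero. Toric rank is additive, so $t(A_i)=\dim A_i>0$. By (U2), the corresponding idempotent of $\operatorname{End}(A)\otimes\QQ$ induces adjoint endomorphisms of $L_A$ and $M_A$ which are not scalars. This contradicts rigidity.
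\end{proof}

\begin{prop}\label{prop:test}
In each of the two cases of Theorem~\ref{thm:generic}, there is an abelian variety $A'$ over $\K$ of the kind described there, such that $t(A')=g$, $\rho(A')=m$, and the period pairing of $A'$ is rigid.
\end{prop}

\begin{proof}
We first construct $A'$, and check genericity at the end.

For the first case, choose a positive definite real symmetric $g\times g$ matrix $Q$ whose entries $Q_{ij}$ with $i\le j$ are $\QQ$-linearly independent. The quotient of the analytic torus $\mathbb G_m^g$ by the lattice generated by the columns of $(s^{Q_{ij}})$ is a principally polarized abelian variety $A'$ with period matrix $Q$ (see \cite[\S2]{BL}). Thus $t(A')=g$ and $\rho(A')=g(g+1)/2$. Suppose that $T^{\mathsf T}Q=QT'$ for rational matrices $T$ and $T'$. By the independence of the entries, $T^{\mathsf T}S=ST'$ for every symmetric matrix $S$. Taking $S$ to be the identity gives $T'=T^{\mathsf T}$. This matrix then commutes with all symmetric matrices, so it is a scalar.

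For the second case, let $\Gamma$ be the complete graph on four vertices if $g=3$, and the prism over a $(g-1)$-gon if $g\ge4$. This graph is trivalent and $3$-connected, it has $3g-3$ edges, and its first Betti number is $g$. Give the edges $\QQ$-linearly independent lengths. Placing a projective line with three marked points at each vertex gives a metrized complex of curves in the sense of \cite{AB}. Every metrized complex with edge lengths in the value group arises from a semistable model of a curve over $\K$ \cite[Theorem 3.24]{ABBR}. We obtain a curve $X$ of genus $g$ with skeleton $\Gamma$, and we put $A'=\Jac(X)$. By (U3), $t(A')=g$.

By Menger's theorem, the endpoints of any edge $e$ are joined by two edge-disjoint paths avoiding $e$. These give two circuits whose only common edge is $e$, and whose length pairing is $\pm\ell(e)$. Hence $\rho(A')=3g-3$.

Suppose that $[Tx,y]=[x,T'y]$ for all $x,y\in H$. By the independence of the lengths,
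\[
(Tx)(e)\,y(e)=x(e)\,(T'y)(e)\qquad\text{for every edge }e.
\]
Choosing $y$ with $y(e)\ne0$ shows that $(Tx)(e)=\lambda_e\,x(e)$, with $\lambda_e$ independent of $x$. If $x$ is a circuit, then $Tx$ is a flow supported on that circuit, and so is a multiple of $x$. Thus $\lambda_e$ is constant along each circuit. Any two edges of a $2$-connected graph lie on a common circuit, so $T$ is a scalar. By nondegeneracy, so is $T'$.

Finally, let $F\subset\K$ be the algebraic closure of the field generated over $k_0$ by the moduli point of $A'$, respectively of $X$. Then $A'$ is defined over $F$, and Lemma~\ref{lem:trdeg}(1) gives $\trdeg(F/k_0)\ge m$. The moduli space is irreducible of dimension $m$ \cite{DM,FC}, so the moduli point is generic.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:generic}}

Let $F_1\subset k$ be the algebraic closure of the field generated over $k_0$ by the given moduli point. Then $A$ comes from an abelian variety $A_1$ over $F_1$. Let $A'$ be as in Proposition~\ref{prop:test}. Both moduli points are generic, so there is a $k_0$-embedding $F_1\to\K$ under which $A_1$ becomes $A'$.

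The curves $Y$ and $B$, the action of $G$, and the morphisms $Y\to B$ and $Y\to A$ are all defined over a finitely generated $F_1$-subalgebra of $k$. If $B$ is defined over $k_0$, we use a constant model for it. After inverting one element of the subalgebra, the following hold in every closed fiber: the two curves are smooth and connected, with unchanged genera; $G$ acts faithfully on the first; the map to the second is $G$-invariant of degree $|G|$; and the map to $A_1$ is nonconstant. Take a closed fiber, which is defined over $F_1$, and extend scalars to $\K$. In this way we reduce to the case $k=\K$ and $A=A'$.

By Lemma~\ref{lem:trdeg}(2), $A$ is simple. The nonconstant morphism $Y\to A$ therefore induces a surjection $\Jac(Y)\to A$. If $B$ were defined over $k_0$, it would have good reduction, and Theorem~\ref{thm:period}(1) would give $m\le2g-1$. But $m\ge3g-3\ge2g$ for $g\ge3$. This proves (1). For arbitrary $B$, Theorem~\ref{thm:period}(2) gives
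\[
m\le 2g-1+4\,t(\Jac(B))\le 2g-1+4\,g(B),
\]
which proves (2). \qed

\subsection{Points over maximal abelian extensions}

Theorem~\ref{thm:generic}(1) can be restated as follows. The statement also shows that inseparable radicals are of no help in characteristic $p$.

\begin{cor}
Let $A/k$ be as in Theorem~\ref{thm:generic}, and let $B$ be a curve over $k_0$. Let $\Omega$ be the perfect closure of the maximal abelian extension of $k(B)$. Then $A(\Omega)=A(k)$.
\end{cor}

\begin{proof}
A point of $A$ over a finite abelian extension of $k(B)$ is a morphism to $A$ from an abelian cover of $B\otimes k$, so it is constant. In characteristic $p$, multiplication by $p^n$ factors through the $n$-th iterate of Frobenius. Hence any $x\in A(\Omega)$ has a multiple $p^nx$ defined over the maximal abelian extension. Then $p^nx\in A(k)$, and so $x\in A(k)$ because $k$ is algebraically closed.
\end{proof}

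\section{Families of complex abelian varieties}\label{sec:complex}

Over $\CC$, the derivative of the period map takes the place of the length pairing. The Wronskian is replaced by the base point free pencil trick on $\PP^1$, applied to only one character from each pair $\{\chi,\chi^{-1}\}$.

\subsection{Proof of Theorem~\ref{thm:moduli}}

We may assume that $g\ge2$. Abelian covers of $\PP^1$, together with homomorphisms from their Jacobians to members of $Z$, are parametrized by countably many varieties. As in \cite[\S2]{NP}, we therefore obtain a smooth irreducible variety $S$ carrying a family $\mathcal Y$ of $G$-covers of $\PP^1$, a polarized abelian scheme $\mathcal A$ whose moduli map dominates $Z$, and a surjective homomorphism $\varphi:\Jac(\mathcal Y/S)\to\mathcal A$. Let $\pi:Y\to\PP^1$ and $A$ be the fibers at a general point $s\in S$.

In this section we put $H=H^0(Y,\omega_Y)$ and $W=\varphi^*H^0(A,\Omega^1_A)$, so that $\dim W=g$. Let $\kappa:T_sS\to H^1(Y,T_Y)$ be the Kodaira--Spencer map. For $x,y\in H$, define $[x,y]\in T_s^*S$ by
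\[
[x,y](v)=\langle\kappa(v),xy\rangle ,
\]
where the right side is the Serre duality pairing. Spans are now taken over $\CC$. By Griffiths' formula for the derivative of the period map \cite[Chapter 10]{Voi}, $[x,y](v)$ is a fixed nonzero multiple of the intersection product of $\nabla_vx$ with $y$.

The image of $\varphi^*$ is a subvariation of Hodge structure of the first cohomology of $\mathcal Y/S$. Let $N$ be the $(1,0)$-part of its orthogonal complement at $s$. Then $H=W\oplus N$ and $[W,N]=0$. Since $W$ is Lagrangian in $\varphi^*H^1(A,\CC)$, a vector $v$ annihilates $[W,W]$ exactly when it lies in the kernel of the derivative of the period map of $\mathcal A$. As $s$ is general,
\begin{equation}\label{eq:dimZ}
\dim[W,W]=\dim Z .
\end{equation}

The eigensheaves in the decomposition $\pi_*\omega_Y=\bigoplus_\chi\mathcal L_\chi$ are line bundles on $\PP^1$. Put $H_\chi=H^0(\mathcal L_\chi)$, write $x^\chi$ for the component of $x\in H$ in $H_\chi$, and put $W^\chi=\{w^\chi:w\in W\}$. The image of $\kappa$ consists of $G$-invariant classes, so $[H_\chi,H_{\chi'}]=0$ unless $\chi'=\chi^{-1}$. On $H_\chi\times H_{\chi^{-1}}$, the pairing factors through multiplication into $H^0(\mathcal L_\chi\otimes\mathcal L_{\chi^{-1}})$.

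Choose general elements $w_1,w_2\in W$. They are linearly independent, and for every $\chi$ with $W^\chi\ne0$ the common zero divisor of $w_1^\chi$ and $w_2^\chi$ is the base divisor $D_\chi$ of $W^\chi$. Put $R=[w_1,H]+[w_2,H]$. Exactly as in Lemma~\ref{lem:pair}, $\dim R\le2g-1$.

\medskip
\noindent\textbf{Claim:} If $\deg\mathcal L_\chi\le\deg\mathcal L_{\chi^{-1}}$, then $[W^\chi,H_{\chi^{-1}}]\subset R$.
\medskip

We may assume that $W^\chi\neq0$. Put $\mathcal L=\mathcal L_\chi(-D_\chi)$ and $\mathcal L'=\mathcal L_{\chi^{-1}}$. Then $W^\chi\subset H^0(\mathcal L)$, and the sections $w_1^\chi,w_2^\chi$ generate $\mathcal L$. They give an exact sequence
\[
0\to\mathcal L^{-1}\otimes\mathcal L'\to\mathcal L'\oplus\mathcal L'\to\mathcal L\otimes\mathcal L'\to0 .
\]
The first term has nonnegative degree on $\PP^1$, so its $H^1$ vanishes. Hence for $w\in W$ and $z\in H_{\chi^{-1}}$ we can write $w^\chi z=w_1^\chi z_1+w_2^\chi z_2$ with $z_1,z_2\in H_{\chi^{-1}}$. It follows that
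\[
[w^\chi,z]=[w_1^\chi,z_1]+[w_2^\chi,z_2]=[w_1,z_1]+[w_2,z_2]\in R,
\]
which proves the claim.

For $x,y\in W$ we have $[x,y]=\sum_\chi[x^\chi,y^{\chi^{-1}}]$. The claim applies to at least one of $\chi$ and $\chi^{-1}$, and the pairing is symmetric, so every term lies in $R$. Thus $[W,W]\subset R$, and \eqref{eq:dimZ} gives $\dim Z\le2g-1$. \qed

\subsection{Some applications}

Define the \emph{depth} of a complex curve to be the least derived length of the group of a solvable Galois cover of $\PP^1$ which dominates it, or $\infty$ if there is no such cover.

\begin{cor}\label{cor:cardano}
Let $g\ge3$. A very general member of an irreducible subvariety of $\mathcal M_g$ of dimension at least $2g$ has depth at least two. A very general trigonal curve of genus $g$ has depth exactly two.
\end{cor}

\begin{proof}
A nonconstant morphism of curves induces a surjection of Jacobians, so the first assertion follows from Theorem~\ref{thm:moduli} and Torelli's theorem. Trigonal curves depend on $\min(2g+1,3g-3)\ge2g$ moduli. The Galois closure of a triple cover has group contained in $S_3$, which has derived length two.
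\end{proof}

\begin{cor}
The intermediate Jacobian of a very general cubic threefold is not a quotient of the Jacobian of any abelian cover of $\PP^1$.
\end{cor}

\begin{proof}
These abelian varieties have dimension five, and they depend on ten moduli by the Torelli theorem of Clemens and Griffiths \cite{CG}.
\end{proof}

\subsection{Remarks on the hypotheses}

\begin{remark}
Theorem~\ref{thm:moduli} is false in characteristic $p$, which is why the period rank replaces the number of moduli there. For any elliptic curve $C$, the power $C^g$ is a quotient of the Jacobian of an abelian cover of $\PP^1$: take the fiber product of $g$ separable double covers $C\to\PP^1$ with disjoint branch loci. Hence every supersingular abelian variety is such a quotient. The supersingular locus in $\mathcal A_g$ has dimension $\lfloor g^2/4\rfloor$ \cite{LO}, which is at least $2g$ when $g\ge8$.
\end{remark}

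\begin{remark}
Trigonal curves show that Theorem~\ref{thm:moduli} fails for the group $S_3$. In the proof of Theorem~\ref{thm:graph}, commutativity is what makes the whole Wronskian invariant. For an irreducible representation of higher dimension only a trace of the Wronskian is invariant, and its vanishing does not imply \eqref{eq:parallel}. A further idea is therefore needed for Zariski's problem with nested radicals.
\end{remark}

\end{document}
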